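\documentclass{amsart}
\usepackage{amssymb}
\def \bC{{\bf C}}
\def \bF{{\bf F}}
\def \bH{{\bf H}}
\def \bP{{\bf P}}
\def \bS{{\bf S}}
\def \bZ{{\bf Z}}
\def \cG{\mathcal G}
\def \cJ{\mathcal J}
\def \cL{\mathcal L}
\def \cM{\mathcal M}
\def \cO{\mathcal O}
\def \cR{\mathcal R}
\def \cZ{\mathcal Z}
\def \tY{\tilde{Y}}
\def \tX{\tilde{X}}
\def \ta{\tilde{a}}
\def \ra{\rightarrow}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{\bf Examples}
\numberwithin{equation}{section}

\begin{document}
\title{Correspondences of curves and invariant forms mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Buium classified the rational maps over number fields that have an
invariant differential form modulo infinitely many primes, and asked for
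a similar classification of correspondences on curves. We give one, with
no restriction on genera, degrees or ramification: these correspondences
are exactly the covers of spherical, flat and Hecke correspondences. We
also obtain a classification at a single prime, provided that the prime
is large in terms of the genera and the degrees.
\end{abstract}
\maketitle

\section{Motivation and statement of the Theorems}

All curves in this paper are smooth, projective and geometrically
connected. A {\it correspondence} on a curve $Y$ over an algebraically
closed field $k$ is a pair $\sigma=(\sigma_1,\sigma_2)$ of non-constant
separable morphisms of curves $\tY \ra Y$. An {\it invariant form} for
$\sigma$ is a non-zero rational form $\omega=f \cdot (dt)^{\nu}$ on $Y$,
of weight $\nu \neq 0$, such that
\[\sigma_1^* \omega=\sigma_2^* \omega.\]
If the two sides agree only up to a constant factor, $\omega$ is called
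{\it semi-invariant}. Over the algebraic closure $\bF_p^a$ of a finite
field, some power of any semi-invariant form is invariant.

Suppose $\sigma$ is defined over a number field $F \subset \bC$. For
almost all finite places $\wp$ of $F$ it has a reduction
$\bar{\sigma}_{\wp}$, which we view over the algebraic closure of the
residue field. Buium \cite[Theorem 1.2]{Buium} treated the case in which
$\sigma_1$ is the identity of $\bP^1$ and $\deg \sigma_2 \geq 2$. He
proved that if infinitely many $\bar{\sigma}_{\wp}$ have an invariant
form, then $\sigma_2$ is conjugate to a power map, to a Chebyshev
polynomial up to sign, or to a Latt\`es map. In \cite[Remark 1.3]{Buium}
he asked which correspondences have an invariant form modulo almost all
$\wp$, and whether the known ones are essentially the only ones. We show
that they are. We first list them, in a terminology close to that of
\cite{book}.

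\begin{example}
\label{examples}
Let $\bS$ be the sphere $\bP^1$, the plane $\bC$ or the upper half plane
$\bH$. Let $\Gamma \subset Aut(\bS)$ act properly discontinuously, with
finite covolume if $\bS=\bH$, and let $X_{\Gamma}$ be the curve that
compactifies $\Gamma \backslash \bS$. Let $\tau \in Aut(\bS)$ be such
that $\Gamma_{\tau}=\Gamma \cap \tau^{-1}\Gamma\tau$ has finite index in
both $\Gamma$ and $\tau^{-1}\Gamma\tau$. The maps $z \mapsto z$ and
$z \mapsto \tau z$ induce two morphisms
$X_{\Gamma_{\tau}} \ra X_{\Gamma}$. We denote this correspondence by
$[\Gamma,\tau]$.

1) {\it Spherical correspondences}. Here $\bS=\bP^1$, the group $\Gamma$
is finite, and $\tau$ is any M\"obius transformation.

2) {\it Flat correspondences}. Here $\bS=\bC$ and $\tau$ is affine.
Power maps, Chebyshev polynomials and Latt\`es maps belong to this class.

3) {\it Hecke correspondences}. Here $\bS=\bH$ and $\Gamma$ is
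arithmetic. Invariant forms mod $\wp$ for modular and Shimura curves go
back to Ihara \cite{Ihara1}, \cite{Ihara2}. They vanish at the
supersingular points, whose number grows with $\wp$.

4) {\it Uniformizable correspondences}. A correspondence $\sigma$ on $Y$
{\it covers} a correspondence $\rho$ on $X$ if there is a non-constant
separable morphism $\pi:Y \ra X$ such that $(\pi\sigma_1,\pi\sigma_2)$
and $(\rho_1,\rho_2)$ have the same image in $X \times X$. Invariant
forms for $\rho$ then pull back to invariant forms for $\sigma$. We call
a correspondence over $\bC$ {\it uniformizable} if it covers a spherical,
a flat or a Hecke correspondence.
\end{example}

In cases 1 and 3 the forms mod $\wp$ do not, in general, come from a
semi-invariant form in characteristic zero. The object that does exist in
characteristic zero is a projective connection. Assume
$char(k) \neq 2$. A (rational) {\it projective connection} $Q$ on $Y$
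assigns a function $Q_t \in k(Y)$ to each separating $t \in k(Y)$, subject
to the rule
\[Q_u=Q_t \cdot (t')^2+\{t,u\}, \qquad
\{t,u\}=\left(\frac{t''}{t'}\right)'-\frac{1}{2}
\left(\frac{t''}{t'}\right)^2,\]
where primes denote derivatives with respect to $u$. The order of a pole
of $Q$ is computed in a local parameter. Projective connections pull back
along separable maps, and $Q$ is {\it invariant} if
$\sigma_1^*Q=\sigma_2^*Q$.

\begin{thm}
\label{main}
Let $\sigma$ be a correspondence defined over a number field
$F \subset \bC$. The following are equivalent.
\begin{enumerate}
\item $\bar{\sigma}_{\wp}$ has an invariant form for infinitely many
places $\wp$.
\item $\bar{\sigma}_{\wp}$ has an invariant form for all but finitely
many places $\wp$.
\item $\sigma$ has an invariant projective connection over $\bC$.
\item $\sigma$ is uniformizable.
\end{enumerate}
\end{thm}

No bound is assumed on the weights of the forms or on the number of their
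zeros and poles. In fact the number field plays no role, and one large
prime is enough. Define the {\it complexity} of $\sigma$ to be the largest
of $g(Y)$, $g(\tY)$, $\deg \sigma_1$, $\deg \sigma_2$. A {\it reduction}
of a correspondence over $\bC$ is the base change of a model over a
finitely generated ring $\cR \subset \bC$ along a homomorphism
$\cR \ra \bF_p^a$.

\begin{thm}
\label{oneprime}
For every $\kappa$ there are constants $C$ and $p_0$ with the following
property. Let $p>p_0$ and let $\sigma$ be a correspondence over $\bF_p^a$
of complexity at most $\kappa$. Then $\sigma$ has an invariant form if
and only if it has an invariant projective connection with at most $C$
poles, counted with multiplicity. In that case $\sigma$ is a reduction of
a uniformizable correspondence.
\end{thm}

Both Theorems are proved in Section 2. The logarithmic derivative of an
invariant form is an invariant affine connection, and this in turn gives
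a projective connection. In Ihara's examples the supersingular poles
disappear at the second step; cf.\ \cite{Ihara2}. Our main task is to show
that such a cancellation always takes place, if one starts from an affine
connection with as few poles as possible. Suppose many poles survive.
They constrain the $2$-jets of the iterates of $\sigma$, and Stepanov's
method \cite{Stepanov} produces a differential equation of small degree
satisfied by a long range of iterates. A zero estimate in the style of
\cite{MW} converts this equation into an invariant form of bounded
weight. From the divisor of that form we construct an affine connection
with fewer poles, a contradiction.

\begin{rem}
The closest result after \cite{Buium} that we know of is due to Saha
\cite{Saha}. For tame correspondences with
$\deg \sigma_1 \neq \deg \sigma_2$ he bounded the number of zeros and
poles of a semi-invariant form. For pairs of polynomials with
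$\deg \sigma_1 \geq 14 \deg \sigma_2$ he determined the possible forms
and, in weight one, the correspondences. He also observed that his bound
fails for equal degrees, which is the case that occupies most of our
proof.

Covering preserves the ratio of the two degrees, and this ratio is $1$
for spherical and Hecke correspondences. So if the degrees are unequal
and (1) holds, then $\sigma$ covers a flat correspondence and has a
semi-invariant form over $\bC$. For rational maps this gives back Buium's
theorem, by \cite[Remark 1.4]{Buium}.
\end{rem}

\begin{rem}
Mochizuki \cite{Mochizuki2} deduced from Margulis' commensurator theorem
that \'etale correspondences of complex hyperbolic curves with infinite
generic orbits are arithmetic. Our proof that (3) implies (4) is a
reduction to this situation. For correspondences preserving the
Schwarzian equation of a Fuchsian group see also \cite{CFN},
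\cite{BCFN}. Finite orbits of correspondences were studied by Hallouin
and Perret \cite{HP}, Krishnamoorthy \cite{Kr} and Bella\"iche
\cite{Bel}. We use the generic graph and its group of symmetries much as
in \cite{Kr}, and the count with three divisors in Lemma \ref{onecell} is
a variant of the count of singular points in \cite{HP}.
\end{rem}

\begin{rem}
The constants in Theorem \ref{oneprime} come from a compactness argument,
and we give no values for them. Nothing is claimed about primes that are
small compared with the complexity.
\end{rem}

\section{Proof of the Theorems}

Let $\sigma$ be a correspondence over an algebraically closed field $k$
of characteristic $p \neq 2$, and put $K=k(Y)$. An {\it affine
connection} $\theta$ on $Y$ assigns a function $\theta_t \in K$ to each
separating $t \in K$, subject to the rule
\begin{equation}
\label{affine}
\theta_u\, du=\theta_t\, dt+d \log (dt/du).
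\end{equation}
The affine connections form an affine space over the space of rational
$1$-forms. The pole order and the residue of $\theta$ at a point are those
of $\theta_t\, dt$, for a local parameter $t$. A form
$\omega=f \cdot (dt)^{\nu}$ with $\nu$ invertible in $k$ defines an affine
connection $\theta(\omega)$ by $\theta(\omega)_t\, dt=df/(\nu f)$. It has
at most simple poles, with residue $ord_a(\omega)/\nu$ at $a$. Adding
differentials of the third kind, we see that any finitely supported
family of residues with sum $2g(Y)-2$ in $k$ belongs to an affine
connection with at most simple poles. Under pullback by a map with tame
ramification index $e$, an at most simple pole with residue $r$ becomes
one with residue $e(r+1)-1$. Finally, each affine connection gives a
projective connection
\[Q(\theta)_t=\frac{d\theta_t}{dt}-\frac{1}{2}\theta_t^2.\]
These constructions commute with separable pullback. Unless we say
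otherwise, poles are counted without multiplicity.

\begin{lem}
\label{cartier}
Assume $p>0$ and that $\sigma$ has an invariant form. Then $\sigma$ has
invariant affine connections. Among those with the least number of poles
there is one whose poles are all simple.
\end{lem}

\begin{proof}
We first argue as in \cite[Lemma 2.4]{Buium}. Let
$\omega=f \cdot (dt)^{\nu}$ be invariant with $p \mid \nu$. If $df \neq 0$
then $df/f$ is an invariant form of weight one. If $df=0$ then $\omega$ is
the $p$-th power of an invariant form. So we may assume $p \nmid \nu$, and
$\theta(\omega)$ is an invariant affine connection.

The Cartier operator is additive, fixes logarithmic differentials and
commutes with separable pullback. By Equation \ref{affine}, applying it
to the forms $\theta_t\, dt$ takes an invariant affine connection to
another one. It creates no new poles, does not raise the order of a
simple pole, and lowers the order of every multiple pole. It suffices to
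iterate it.
\end{proof}

We regard $Y(k)$ as the set of vertices of an undirected graph, in which
each $\ta \in \tY(k)$ is an edge joining $\sigma_1(\ta)$ and
$\sigma_2(\ta)$. The connected components are the {\it orbits}. Let $L$
be a separable closure of $K$, and make $Y(L)$ into a graph in the same
way. Let $x \in Y(L)$ be the tautological point and let $\cG$ be its
orbit. For real $n \geq 0$ let $B_n \subset \cG$ be the ball of radius $n$
about $x$. The value of $f \in K$ at $y \in \cG$ is written
$f(y) \in L$. Each place of $L$ specializes $\cG$ onto an orbit in $Y(k)$,
and paths lift because the $\sigma_i$ are finite and flat. In particular
$|B_n|$ is the largest cardinality of a ball of radius $n$ in $Y(k)$.

Embed $k(\tY)$ in $L$ by means of $\sigma_1$, and extend $\sigma_2^*$ to
an automorphism $\gamma_0$ of $L$. Put
\[U=Gal(L/K), \qquad G=\langle U,\gamma_0 \rangle \subset Aut(L/k).\]
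The groups $U$ and $\gamma_0U\gamma_0^{-1}$ meet in an open subgroup of
each. So $G$ is a totally disconnected locally compact group, with $U$ as
a compact open subgroup. It acts transitively on the graph $\cG$, the
stabilizer of $x$ is $U$, and
$B_n=(U \cup U\gamma_0U \cup U\gamma_0^{-1}U)^nx$ for integers
$n \geq 1$. Forms and connections make sense over $L$. Those fixed by $G$
are exactly the invariant ones on $Y$.

\begin{lem}
\label{linear}
If $p=0$ and $|B_n|=O(n)$, then $\sigma$ has an invariant projective
connection.
\end{lem}

\begin{proof}
Losert \cite{Losert} proved that a compactly generated locally compact
group of polynomial growth has a compact normal subgroup with Lie
quotient. Let $H$ be such a subgroup of $G$. As $G/H$ is totally
disconnected, it is discrete, so $H$ is open. Hence $L^H$ is the function
field of a curve $X$ on which $G$ acts. It is enough to find a projective
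connection on $X$ fixed by $Aut(X)$. Take $Q(\theta(\eta))$, where $\eta$
is the differential of a coordinate if $g(X)=0$, a regular $1$-form if
$g(X)=1$, and the differential of a non-constant function on $X/Aut(X)$
if $g(X) \geq 2$.
\end{proof}

\begin{prop}
\label{charzero}
A correspondence over $\bC$ with an invariant projective connection $Q$
is uniformizable.
\end{prop}

\begin{proof}
We shall find a quotient of $Y$ on which the correspondence is \'etale in
the sense of orbifolds. For a place $v$ of $L$ over $\bC$, let $L_v$ be
the union of the completions at $v$ of the finite extensions of $K$. This
is a field of Puiseux series. Call $v$ {\it admissible} if some vertex
$\gamma x$ specializes at $v$ to a point where $Q$ is regular. The
completion of $\gamma K$ then has a uniformizer $z$ with $Q_z=0$. Two
solutions of $Q_z=0$ in $L_v$ differ by a M\"obius transformation. Hence
this completion $M_v=\bC((z))$ depends only on $v$, and not on $\gamma$.
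Let $J_v \subset \gamma U\gamma^{-1}$ be the group obtained by restricting
$Gal(L_v/M_v)$ to $L$. It fixes every vertex that specializes to a regular
point of $Q$. The group $G$ permutes the admissible places and the fields
$M_v$, so the union $\cJ$ of all the $J_v$ is stable under conjugation.

Since $Q$ has finitely many poles, there is an $m$ such that, for every
admissible $v$, each vertex of $\cG$ is within distance $m$ of a vertex
fixed by $J_v$. So each $j \in \cJ$ moves every vertex by at most $2m$,
and $j^l$ acts trivially on $\cG$ for $l=|B_m|!$.

Let $H$ be the normal subgroup generated by $\cJ$. We show that $Hx$ is
finite, by adapting the proof of Dicman's lemma. The elements of $\cJ$
have a finite number $q$ of distinct restrictions to $B_{2ml}$. Write a
vertex of $Hx$ as $j_1 \cdots j_nx$, with $j_i \in \cJ$ and $n$ minimal.
If $n>q(l-1)$, then $l$ of the factors have the same restriction. Move
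these to the right end of the product, replacing the other factors by
conjugates. Their product acts on $x$ as the $l$-th power of any one of
them, so it can be deleted. This contradicts minimality, and so
$n \leq q(l-1)$.

Thus $U$ has finite index in $HU$, and $K'=L^{HU}$ is the function field
of a curve $X$ dominated by $Y$. The field $K' \cdot \gamma_0K'$ defines
a correspondence $\rho_1,\rho_2:\tX \ra X$ covered by $\sigma$, and $Q$
descends to $X$. Let $X^{\circ}$ and $\tX^{\circ}$ be the cofinite sets of
points lying below admissible places. The places over a point of $X$ are
conjugate under $HU$, so $\rho_i^{-1}(X^{\circ})=\tX^{\circ}$. If $v$ is
admissible, then $J_v \subset H$ fixes $K'$ and $\gamma_0K'$, and these
fields therefore lie in $M_v$. For the points $a \in X$ and $\ta \in \tX$
below $v$, let $\mu(a)$ and $\tilde{\mu}(\ta)$ be the degrees of $M_v$
over the corresponding completions. They do not depend on the choice of
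$v$, they equal $1$ at almost all points, and
\[\mu(\rho_i(\ta))=e_{\rho_i}(\ta) \cdot \tilde{\mu}(\ta), \qquad i=1,2,\]
where $e$ denotes the ramification index. So both $\rho_i$ are finite
orbifold coverings $(\tX^{\circ},\tilde{\mu}) \ra (X^{\circ},\mu)$.

An orbifold Riemann surface is covered by $\bP^1$, $\bC$ or $\bH$, unless
it is the sphere with $\mu=1$ outside $\{0,\infty\}$ and
$\mu(0) \neq \mu(\infty)$; see \cite[Appendix E]{Milnor}. This exception
does not occur. Indeed, at $a \in X^{\circ}$ the connection $Q$ has at
most a double pole, with leading coefficient $(1-\mu(a)^{-2})/2$, and it
is regular if $\mu(a)=1$. In the exceptional case we would have
$Q_t=c/t^2$, and the coefficients at $0$ and $\infty$ would be equal.

Let $\tilde{\varphi}:\bS \ra \tX^{\circ}$ be the universal orbifold
covering. Then $\varphi=\rho_1\tilde{\varphi}$ and
$\rho_2\tilde{\varphi}$ are both universal coverings of $X^{\circ}$, so
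$\rho_2\tilde{\varphi}=\varphi\tau$ for some $\tau \in Aut(\bS)$. Let
$\Gamma$ be the deck group of $\varphi$. That of $\tilde{\varphi}$ has
finite index in $\Gamma$ and in $\tau^{-1}\Gamma\tau$, and $\sigma$ covers
$[\Gamma,\tau]$. We are done unless $\bS=\bH$, in which case $\Gamma$ is a
lattice. By Margulis \cite[Chapter IX]{Margulis}, a lattice of infinite
index in its commensurator is arithmetic. Otherwise
$\Gamma'=\langle \Gamma,\tau \rangle$ is again a lattice. Then $\sigma$
covers the identity correspondence of $X_{\Gamma'}$, and hence that of
$\bP^1$, which is spherical.
\end{proof}

The next Proposition extends the examples in \cite{Buium}, \cite{Ihara1},
\cite{Ihara2}. We give a proof that does not use integral models of
Shimura curves. Its ingredients are the bundle of Frobenius liftings, as
in \cite{Mochizuki1}, \cite{LSZ}, and a finiteness argument from
\cite{LS}.

\begin{prop}
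\label{converse}
Let $\sigma$ be a uniformizable correspondence with a model over a
finitely generated ring $\cR \subset \bC$. After inverting a non-zero
element of $\cR$, the reduction of $\sigma$ along every homomorphism
$\cR \ra \bF_p^a$ has an invariant form.
\end{prop}

\begin{proof}
By Chevalley's theorem we may enlarge $\cR$ by finitely many elements. So
we may assume that $\cR$ is smooth over $\bZ$, and that all the complex
curves and maps used below have good, tame reduction over $\cR$. It
suffices to treat $\sigma=[\Gamma,\tau]$.

In the spherical case the reductions of $\Gamma$ and $\tau$ generate a
finite subgroup of $PGL_2(\bF_p^a)$. If $h$ generates its field of
invariants, then $dh$ is an invariant form. In the flat case the
translations have some finite index $\nu$ in $\Gamma$, and $(dz)^{\nu}$
descends to a semi-invariant rational form on $X_{\Gamma}$. A power of
its reduction is invariant.

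In the Hecke case choose a torsion-free normal subgroup
$\Gamma_0 \subset \Gamma$ of finite index. Let $X=X_{\Gamma_0}$, let $D$ be
its divisor of cusps, and let $\cL=\Omega^1_X(D)$, so that $\deg \cL>0$.
Consider the finitely many correspondences $\rho=[\Gamma_0,\gamma]$, where
$\gamma$ is $\tau$ or a representative of $\Gamma/\Gamma_0$. The maps
$\rho_1,\rho_2$ are \'etale outside the cusps, and
$\rho_1^*\cL=\rho_2^*\cL$. Reduce along $\cR \ra \bF_p^a$, and until the
end of the proof use ``invariant'' with reference to all these $\rho$. It
is enough to find an invariant effective divisor $E \neq 0$ on $X$.
Indeed, line bundles of degree zero over $\bF_p^a$ are torsion, so some
positive power of $\cL$ has a section whose divisor is a multiple of $E$.
This section is semi-invariant. A power of it is invariant and descends
to the required form on $X_{\Gamma}$.

As $\cR$ is smooth, all our data lift to the Witt vectors of length two.
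The local liftings of the absolute Frobenius of $X$ that pull $D$ back to
$pD$ form a torsor under $\cL^{-p}$; see \cite[\S 9]{EV}. Such a lifting
extends uniquely to a tame cover that is \'etale outside $D$. Thus the
pullbacks of the torsor by $\rho_1$ and $\rho_2$ are identified. The
torsor is non-trivial, since the differential of a global lifting,
divided by $p$, would be a non-zero map $\cL^p \ra \cL$. Its iterated
Frobenius pullbacks are non-trivial too. For the kernel of
$H^1(\cL^{-p^j}) \ra H^1(\cL^{-p^{j+1}})$ is a subquotient of
$H^0(\Omega^1_X \otimes \cL^{-p^{j+1}})=0$.

Complete the torsor under $\cL^{-p^j}$ to a ruled surface $\bP_j$ over
$X$. We have identifications $\rho_1^*\bP_j \simeq \rho_2^*\bP_j$. The
section at infinity $C_j$ is invariant, and $C_j^2=p^j\deg \cL$. Any
other section meets $C_j$, because the torsor is non-trivial. So it
suffices to find a second invariant section of some $\bP_j$, and to take
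for $E$ its intersection with $C_j$.

A ruled surface has at most one section of negative self-intersection. If
some $\bP_j$ has one, then its two pullbacks coincide, and it is
invariant. Otherwise all the $\bP_j$ are semistable. They are defined,
together with their identifications, over a fixed finite field. Over this
field there are only finitely many semistable ruled surfaces on $X$, each
with finitely many possible identifications. Hence
$\bP_j \simeq \bP_{j'}$, compatibly with the identifications, for some
$j \neq j'$. The image of $C_{j'}$ is then an invariant section of $\bP_j$
different from $C_j$.
\end{proof}

We come to the main step. Consider a sequence of correspondences
$\sigma^{(i)}$ over $\bF_{p_i}^a$, of bounded complexity, with
$p_i \ra \infty$. Fix a non-principal ultrafilter on the set of indices.
The $\sigma^{(i)}$ are given by equations of bounded degree, so they
define a correspondence $\sigma^{\infty}$ over the ultraproduct
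$k^{\infty}$ of the fields $\bF_{p_i}^a$. This field is algebraically
closed of characteristic zero. An invariant projective connection for
$\sigma^{\infty}$ amounts to invariant projective connections for the
$\sigma^{(i)}$, for a set of $i$ in the ultrafilter, whose polar divisors
have bounded degree.

\begin{prop}
\label{key}
If every $\sigma^{(i)}$ has an invariant form, then $\sigma^{\infty}$ has
an invariant projective connection.
\end{prop}

The proof takes five Lemmas, in all of which {\it we assume that the
Proposition fails} for the given sequence. We drop the index $i$ and write
$k=\bF_p^a$. Assertions are meant to hold for a set of indices in the
ultrafilter, and limits and the symbols $O$, $o$ refer to the ultrafilter.
A {\it constant} is a number independent of the index. Note that a bounded
integer is a constant, and that a non-negative quantity is either $o(N)$
or at least $cN$ for some constant $c>0$.

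Fix a separating $t \in K$ of bounded degree. Call an edge {\it ramified}
if $\sigma_1$ or $\sigma_2$ ramifies there. Let $\Sigma \subset Y(k)$
consist of the ends of the ramified edges and the zeros and poles of
$dt$. Then $|\Sigma|=O(1)$. Delete the ramified edges from $Y(k)$, and call
the components of the remaining graph {\it cells}. Each orbit consists of
$O(1)$ cells. An unramified edge identifies the completed local rings at
its ends, so the orders and residues of invariant forms, and the pole
orders of invariant connections, do not vary within a cell. We shall meet
integer valued functions $\alpha$ satisfying
\begin{equation}
\label{rule}
e_{\sigma_1}(\ta) \cdot \alpha(\sigma_1(\ta))=
e_{\sigma_2}(\ta) \cdot \alpha(\sigma_2(\ta))
\end{equation}
for all edges $\ta$. Such a function takes a single value on each cell. On
each orbit, either it vanishes or the ratios of its values are positive
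and bounded.

For a divisor $E$ let $\|E\|$ be the sum of the absolute values of its
coefficients. We call a divisor $E$ on $Y$ {\it almost invariant} if
$\|\sigma_1^*E-\sigma_2^*E\|=O(1)$. A finite set that is a union of cells,
viewed as a reduced divisor, is almost invariant.

Choose $\theta$ as in Lemma \ref{cartier}. Let $A_0$ be the set of poles
of $Q=Q(\theta)$ and put $N=|A_0|$. These poles are at most double, so our
assumption gives $N \ra \infty$. They are poles of $\theta$, so
\begin{equation}
\label{minimal}
\text{every invariant affine connection has at least $N$ poles.}
\end{equation}
Since $A_0$ is almost invariant,
$(\deg \sigma_1-\deg \sigma_2)N=O(1)$, and therefore
$\deg \sigma_1=\deg \sigma_2$. (This step is the argument of
\cite[Theorem 1.1]{Saha}.)

We record the $2$-jets of the iterates of $\sigma$ by means of the
elements
\[s_y=\frac{dt(x)}{dt(y)}, \qquad r_y=\frac{1}{s_y}\frac{ds_y}{dt(y)}
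\qquad (y \in \cG)\]
of $L$. For $y,y' \in \cG$ the chain rule gives
\begin{equation}
\label{chain}
s_{y'}=us_y, \quad r_{y'}=ur_y+w, \qquad \text{where} \quad
u=\frac{dt(y)}{dt(y')}, \quad w=\frac{1}{u}\frac{du}{dt(y')}.
\end{equation}
Given $y \in B_n$, choose a path $x=y_0,y_1,\ldots,y_l=y$ with $l \leq n$.
Let $Y'$ be the curve whose function field is generated over $K$ by the
coordinates of the edges of this path. The $y_j$ are morphisms
$Y' \ra Y$. They all have the same degree $m$, because
$\deg \sigma_1=\deg \sigma_2$. Call $P \in Y'(k)$ {\it good} if
$y_j(P) \notin \Sigma$ for all $j$, and {\it bad} otherwise.

\begin{lem}
\label{paths}
The following hold, with implied constants independent of $n$ and $y$.
\begin{enumerate}
\item The sum of the ramification indices $e_x(P)$ over the bad points is
at most $(n+1)|\Sigma|m$.
\item The functions $s_y,r_y$ have degree $O(nm)$ on $Y'$. For every
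divisor $E$ on $Y$ we have
$\|x^*E-y^*E\| \leq nm\|\sigma_1^*E-\sigma_2^*E\|$.
\item At a good point $P$ the maps $x,y$ are \'etale, and $a=x(P)$,
$b=y(P)$ lie in the same cell. With $z=t(y)-t(b)$, $s=s_y(P)$ and
$r=r_y(P)$, we have $s \neq 0$ and
\[t(x)-t(a)=sz+\tfrac{1}{2}srz^2+\cdots.\]
\end{enumerate}
\end{lem}

\begin{proof}
If $j$ is the first index with $y_j(P) \in \Sigma$, the preceding edges
are unramified at $P$, so $e_x(P)=e_{y_j}(P)$. As
$\deg y_j^*\Sigma=|\Sigma|m$, this gives (1). Each edge of the path is a
morphism $Y' \ra \tY$ of degree at most $m$. For consecutive vertices, the
functions $u,w$ in Equation \ref{chain} are pullbacks by this morphism of
functions of bounded degree, and $y_{j-1}^*E-y_j^*E$ is the pullback of
$\pm(\sigma_1^*E-\sigma_2^*E)$. Summing along the path gives (2). Finally,
$Y'$ is the normalization of a component of an iterated fiber product of
copies of $\tY$. At a good point all the maps involved are \'etale, and
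$t-t(a)$, $t-t(b)$ are local parameters. This gives (3).
\end{proof}

\begin{lem}
\label{growth}
For every constant $c>0$ we have $|B_{cN}|/N \ra \infty$.
\end{lem}

\begin{proof}
For a constant $l$, the number $|B_l|$ is the same for $\sigma$ and for
$\sigma^{\infty}$, by its description in terms of $k$-points. By Lemma
\ref{linear}, $|B_l|/l$ is arbitrarily large for suitable constants $l$.
If $n \geq l$ is an integer and $B_n \neq \cG$, we can place at least
$n/(2l+1)$ disjoint balls of radius $l$ along a geodesic of length $n$
starting at $x$. Since $G$ is transitive, it follows that
\begin{equation}
\label{packing}
|B_{2n}|/n \ra \infty \quad \text{whenever } n \ra \infty
\text{ and } B_n \neq \cG.
\end{equation}

Suppose $|B_{cN}|=O(N)$. By Equation \ref{packing}, $\cG$ is finite of
cardinality $M=O(N)$. Also $M \ra \infty$, and Equation \ref{packing} shows
that $\cG=B_n$ for some $n=o(M)$. We shall construct an invariant affine
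connection with $o(M)$ poles, contrary to (\ref{minimal}).

The group $G$ is now compact. Its fixed field defines a separable map of
curves $\pi:Y \ra Z$ of degree $M$, with $\pi\sigma_1=\pi\sigma_2$, whose
fiber through $x$ is $\cG$. The components of $Y \times_Z Y$ are the
images of the curves $Y'$ under $(x,y)$, one for each $U$-orbit in $\cG$.
In particular the fibers of $\pi$ are the orbits. Consider a component of
degree $m_0$ over the first factor. If a point $(a,b)$ on it has its
coordinates in different cells, then all its preimages in $Y'$ are bad,
and the sum of $e_x$ over them is at least $m/m_0$. By Lemma \ref{paths}
there are at most $(n+1)|\Sigma|m_0$ such points. The $m_0$ add up to $M$.
So only $o(M^2)$ pairs of points lie in the same fiber but in different
cells.

Hurwitz' formula gives
\[2g(Y)-2 \geq M(2g(Z)-2)+\sum_{z \in Z} (M-|\pi^{-1}(z)|),\]
with equality if $\pi$ is tame. The function $e_{\pi}$ satisfies Equation
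\ref{rule}. A fiber that avoids $\Sigma$ is a single cell, so if it is
ramified it has at most $M/2$ points. Hence $\pi$ has $O(1)$ branch
points. Call a branch point {\it thin} if its fiber has $o(M)$ points, and
{\it thick} otherwise. Over a thick point $z$ the function $e_{\pi}$ is
bounded. By the count of pairs, one cell $A_z$ contains all but $o(M)$
points of the fiber. If $e_z$ is the value of $e_{\pi}$ on $A_z$, then
$|\pi^{-1}(z)|=M/e_z+o(M)$.

There is an affine connection on $Z$ that has at most simple poles, is
regular outside the branch points, and has residue $1/e_z-1$ at each
thick $z$. If there is a thin point, we use it to adjust the sum of the
residues. If there is none, then $\pi$ is tame, and Hurwitz' formula reads
$\sum (1/e_z-1)=2g(Z)-2+o(1)$. The denominators are bounded, so the error
term is zero and the sum is already correct. The pullback of this
connection is invariant. It is regular on the unramified fibers and on
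the $A_z$, so it has $o(M)$ poles.
\end{proof}

Let $k_1$ be an algebraic closure of $L$. We use it as a new field of
constants, so that $\cG$ becomes a set of closed points of
$Y_1=Y \otimes_k k_1$. By Lemma \ref{growth}, {\it a non-zero function of
degree $O(N)$ on $Y_1$ cannot vanish on $B_{cN}$}. The {\it height} of a
polynomial with coefficients algebraic over $k_1(Y)$ is the projective
height of its vector of coefficients. Heights are normalized so that the
height of $f \in k_1(Y)$, that is, of $(1:f)$, is $\deg f$. By Gauss'
lemma the height of polynomials is additive in products. So the height of
a polynomial bounds those of its factors, of the ratios of its
coefficients and, in one variable, of its roots.

For $a,b \in Y(k)$ let $\Lambda_{ab} \subset k^2$ be the set of all values
$(s_y(P),r_y(P))$, for all paths and all good points $P$ with $x(P)=a$ and
$y(P)=b$.

\begin{lem}
\label{auxiliary}
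Let $A$ be a finite set that is a union of cells, with $|A| \ra \infty$.
Let $\delta$ and $0<\epsilon \leq 1/(4\deg t)$ be constants, and let
$V \subset k[S,R]$ be a non-zero space of polynomials of degree at most
$\delta$. Assume that for all $a,b \in A$ the restriction of $V$ to
$\Lambda_{ab}$ has dimension at most $\epsilon^2\dim V$. Then there are a
constant $c>0$ and a non-zero $\Phi \in k_1[t] \otimes_k V$, of degree at
most $\epsilon|A|$ in $t$, such that
\[\Phi(t(y),s_y,r_y)=0 \quad \text{for all } y \in B_{c|A|}.\]
\end{lem}

\begin{proof}
Consider the polynomials $\Phi_0 \in k[t_1,t_2] \otimes V$ of degree at
most $\epsilon|A|$ in each $t_j$. They form a space of dimension greater
than $\epsilon^2|A|^2\dim V$. So there is a non-zero one such that
$\Phi_0(t(a),t(b),S,R)$ vanishes on $\Lambda_{ab}$ for all
$a,b \in A \setminus \Sigma$. Let $y \in B_n$. By Lemma \ref{paths}, the
function $\Phi_0(t(x),t(y),s_y,r_y)$ on $Y'$ has degree at most
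\[m(2\epsilon|A|\deg t+O(n)) \leq m(|A|/2+O(n)).\]
It vanishes at every good point $P$ with $x(P) \in A$, and there are at
least $m(|A|-(n+1)|\Sigma|)$ of these. So it is zero if $n \leq c|A|$ and
$c$ is small. Take $\Phi=\Phi_0(t(x),t,S,R)$. It is non-zero because
$t(x) \in k_1$ is transcendental over $k$.
\end{proof}

\begin{lem}
\label{bounded}
There is an invariant form $\omega=f \cdot (dt)^{\nu}$ with $\nu>0$
constant and $\deg f=O(N)$.
\end{lem}

\begin{proof}
For $a \in A_0 \setminus \Sigma$ write
$Q_t=c_a(t-t(a))^{-2}+c'_a(t-t(a))^{-1}+\cdots$, where
$(c_a,c'_a) \neq (0,0)$. Invariance of $Q$ gives
$Q_t(y)=Q_t(x)s_y^2+\{t(x),t(y)\}$. Comparing the coefficients of $z^{-1}$
by means of Lemma \ref{paths}(3), we find
\[c'_b=c_ar+c'_as \quad \text{for all } (s,r) \in \Lambda_{ab}.\]
So $\Lambda_{ab}$ lies on a line. Let $V$ be the space of all polynomials
in $S,R$ of degree at most $\delta$. It has dimension
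$l=(\delta+1)(\delta+2)/2$, and its restriction to a line has dimension
$\delta+1$. For a large constant $\delta$, Lemma \ref{auxiliary} applies
to $A_0$ with $\epsilon=1/(4\deg t)$. We get a non-zero
$\Phi \in k_1(Y)[S,R]$, of height at most $N/4$, that vanishes at
$(y,s_y,r_y)$ for $y \in B_{cN}$.

Let $L_1$ and $G_1$ be the field and the group attached to
$\sigma \otimes k_1$, as $L$ and $G$ were attached to $\sigma$. View
$(S,R)$ as the coordinates $(\eta/dt,\vartheta_t)$ on the plane of pairs
consisting of a $1$-form $\eta$ and an affine connection $\vartheta$ of
$L_1/k_1$. The action of $G_1$ on this plane gives a semilinear action on
$L_1[S,R]$ that preserves degrees. Explicitly,
\[\gamma\Phi=\Phi(\gamma t,\ uS,\ uR+w), \qquad
u=\frac{dt}{d(\gamma t)}, \quad w=\frac{1}{u}\frac{du}{d(\gamma t)}.\]
Let $W_j$ be the $L_1$-span of the $\gamma\Phi$ for which $\gamma$ moves
the tautological point a distance at most $j$. If $W_j=W_{j+1}$ then $W_j$
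is stable under $G_1$. Since $\dim W_j \leq l$, the space $W=W_l$ is
stable. Choose a basis $\Phi_1,\ldots,\Phi_q$ of $W$ among the translates
that define it. Their coefficients are functions of degree $O(N)$ on a
cover $Y''$ of $Y_1$ of bounded degree, over which the corresponding paths
are defined. A point $P \in Y''(k_1)$ above $y \in B_{cN-l}$ specializes
these paths to paths from $y$ that stay in $B_{cN}$. By Equation
\ref{chain},
\begin{equation}
\label{vanish}
\Phi_j(P,s_y,r_y)=0, \qquad j=1,\ldots,q.
\end{equation}

Let $\cZ$ be the set of common zeros of $W$ with $S \neq 0$, over an
algebraic closure of $L_1$. We claim that $\cZ$ is not empty. Otherwise
$S^e=\sum H_j\Phi_j$, where $e$ and the degrees of the polynomials $H_j$
are bounded in terms of $\delta$, by the effective Nullstellensatz
\cite{Kollar}. By Cramer's rule we may take the coefficients of the $H_j$
to be functions of degree $O(N)$ on $Y''$. Since $s_y \neq 0$, every $P$ in
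Equation \ref{vanish} is a pole of one of these coefficients. Hence
$|B_{cN-l}|=O(N)$, contrary to Lemma \ref{growth}.

Next we claim that the greatest common divisor $\Psi$ of $W$ does not
involve $R$. The group $G_1$ preserves $\Psi$ up to scalars, and $\Psi$
has height at most $N/4$ because it divides $\Phi$. Write
$\Psi=\sum S^j\Psi_j(R)$. Each $\Psi_j$ is also preserved up to scalars.
Suppose one of them has positive degree. This degree is less than $p$,
and the mean of the roots is a $G_1$-invariant affine connection
$\vartheta$, with $\deg \vartheta_t \leq N/4$. The function $\vartheta_t$
is defined over a finitely generated $k$-subalgebra of $k_1$.
Specializing at a general $k$-point, we obtain an invariant affine
connection on $Y$ with at most $N/4+|\Sigma|$ poles. This contradicts
(\ref{minimal}).

It follows that $\Phi$ and a general $k_1$-linear combination of the
$\Phi_j$ are coprime in $L_1(S)[R]$. Take their resultant with respect to
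$R$, or $\Phi$ itself if $\Phi$ does not involve $R$. This is a non-zero
polynomial in $S$, of bounded degree and of height $O(N)$, that vanishes
on $\cZ$. So $S$ takes on $\cZ$ a bounded number $\nu \geq 1$ of values,
each of height $O(N)$. They lie in $L_1$ because $p$ is large. The group
$G_1$ permutes the corresponding non-zero $1$-forms $S\,dt$. Their product
is an invariant form $f \cdot (dt)^{\nu}$ on $Y_1$ with $\deg f=O(N)$, and
we specialize it to $k$ as before.
\end{proof}

Fix such an $\omega$ and put $\alpha(a)=ord_a(\omega)+\nu$. This function
satisfies Equation \ref{rule}; cf.\ \cite[Lemma 2.2]{Buium}. Applying
(\ref{minimal}) to $\theta(\omega)$, we see that $\omega$ has at least $N$
zeros and poles. In particular $\deg f \geq N/3$.

\begin{lem}
\label{onecell}
There is a cell $A$, on which $\alpha=0$, that contains all but $o(N)$ of
the zeros and poles of $\omega$.
\end{lem}

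\begin{proof}
Fix a constant integer $j \neq 0,\nu$. We first show that the set
$A'=\{\alpha=j\}$ has $o(N)$ points. Suppose not. Invariance of $\omega$
gives
\begin{equation}
\label{fy}
f(y)=f(x)s_y^{\nu} \qquad (y \in \cG).
\end{equation}
For $a,b \in A' \setminus \Sigma$, let $f_a,f_b$ be the leading
coefficients of $f$ in the parameters $t-t(a)$, $t-t(b)$. Then
$f_b=f_as^j$ on $\Lambda_{ab}$, so $s$ takes at most $|j|$ values there.
Apply Lemma \ref{auxiliary} to $A'$ and to the space of polynomials in $S$
alone of large constant degree. Since $|A'|=O(N)$ and $\epsilon$ may be as
small as we wish, we get a polynomial $\Phi(S)$ of height less than
$N/(3\nu)$. Every root of $f(x)S^{\nu}-f \in k_1(Y)[S]$ has height
$(\deg f)/\nu \geq N/(3\nu)$. So the two polynomials are coprime, and their
resultant is a non-zero function of degree $O(N)$ on $Y_1$. By Equation
\ref{fy} it vanishes on a ball $B_{cN}$, contrary to Lemma \ref{growth}.

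The number of points with $|ord(\omega)| \geq j$ is at most $O(N)/j$,
uniformly in $j \geq 1$. Together with the preceding paragraph, this shows
that all but $o(N)$ of the zeros and poles lie in $\Pi=\{\alpha=0\}$. In
particular $|\Pi| \geq N-o(N)$.

Suppose no cell contains all but $o(N)$ points of $\Pi$. Then $\Pi$ splits
into two unions of cells $E_1,E_2$, each with at least $cN$ points for
some constant $c>0$. Let $E_3$ be the divisor of zeros of $\omega$. Its
degree is $O(N)$ and at least $|\Pi|-O(1)$. The two pullbacks of the
divisor of $\omega$ differ by $\nu$ times the difference of the
ramification divisors. So this divisor is almost invariant, and so is its
positive part $E_3$. Thus $E_1,E_2,E_3$ are almost invariant effective
divisors, with disjoint supports and with degrees comparable to $N$.

Put $M=100\max \deg E_j$ and $n_j=\lceil M/\deg E_j \rceil$; the $n_j$ are
bounded. Let $I_j$ be the ideal sheaf of the subscheme $E_j \times E_j$ of
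$Y \times Y$. It is locally a complete intersection, so $I_j^{n_j}$ has
colength
\[\frac{n_j(n_j+1)}{2}(\deg E_j)^2<0.52\,M^2.\]
Let $\cM$ be a line bundle on $Y$ of degree $1.3\,M+g(Y)$. Then
$h^0(\cM \boxtimes \cM)>1.69\,M^2$, so $\cM \boxtimes \cM$ has a non-zero
section $\phi$ lying in all three ideals $I_j^{n_j}$. For $y \in B_n$, the
pullback $\phi(x,y)$ to $Y'$ is a section of a line bundle of degree
$m(2.6\,M+2g(Y))$. It vanishes on the divisor
$\sum n_j\min(x^*E_j,y^*E_j)$, whose degree is at least $m(3M-O(n))$ by
Lemma \ref{paths}(2). Hence $\phi(x,y)=0$ for $y \in B_{c'N}$, with
$c'>0$ constant. But $\phi(x,\cdot)$ is a non-zero section on $Y_1$ with
$O(N)$ zeros. This contradicts Lemma \ref{growth}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $A$ be as in Lemma \ref{onecell} and let $\Pi_1$ be its orbit. We have
$\alpha=0$ on $\Pi_1$, so $|\Pi_1 \setminus A|=o(N)$. We construct two
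disjoint invariant effective divisors.

At $a \in \Pi_1$ write $\omega=(\lambda(a)+\cdots)(dz/z)^{\nu}$, where $z$
is a local parameter and $\lambda(a) \in k^{\times}$. Along an edge $\ta$,
\[e_{\sigma_1}(\ta)^{\nu}\lambda(\sigma_1(\ta))=
e_{\sigma_2}(\ta)^{\nu}\lambda(\sigma_2(\ta)).\]
Contract each cell of $\Pi_1$ to a point. The resulting graph has $O(1)$
edges. Along any of its simple cycles, the product of the ratios
$(e_{\sigma_1}/e_{\sigma_2})^{\pm 1}$ is a positive rational number, with
bounded numerator and denominator, whose $\nu$-th power is $1$ in $k$.
Since $p \ra \infty$, this number is $1$. So Equation \ref{rule} has a
solution in positive integers on $\Pi_1$. In other words there is an
effective divisor $E$ with support $\Pi_1$ and $\sigma_1^*E=\sigma_2^*E$.

The divisor of zeros of $\omega$ has degree at least $N-o(N)$ and is
supported on $o(N)$ points. Hence $\max \alpha \ra \infty$. Let $T$ be an
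orbit containing a point where the maximum is attained. The values of
$\alpha$ on $T$ have bounded ratios, so $\alpha>\nu$ on $T$. Thus $T$
consists of zeros of $\omega$, and $|T|=o(N)$. By Equation \ref{rule}, the
divisor $E'=\sum_{a \in T}\alpha(a)[a]$ satisfies
$\sigma_1^*E'=\sigma_2^*E'$.

Since $k=\bF_p^a$, a positive multiple of $(\deg E')E-(\deg E)E'$ is the
divisor of a function $h$. After extracting $p$-th roots we may assume
$dh \neq 0$. The divisor of $h$ is invariant, so
$\sigma_1^*h/\sigma_2^*h \in k^{\times}$. Therefore $\xi=dh/h$ is an
invariant $1$-form. Its poles are simple and lie in $\Pi_1 \cup T$. It has
the same residue $\beta$ at all points of $A$.

If $\beta=0$, then $\xi$ has $o(N)$ poles and hence $o(N)$ zeros, so
$\theta(\xi)$ has $o(N)$ poles. If $\beta \neq 0$, then
$\theta(\omega)+\beta^{-1}\xi$ is regular on $A$, because $\theta(\omega)$
has residue $-1$ there. Its poles are among the other zeros and poles of
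$\omega$, so there are $o(N)$ of them. Both cases contradict
(\ref{minimal}).
\end{proof}

The two Theorems now follow.

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1) and apply Proposition \ref{key} to the reductions at an
infinite sequence of suitable places. Here
$\sigma^{\infty}=\sigma \otimes_F k^{\infty}$. So $\sigma$ has an
invariant projective connection over $k^{\infty}$. By specialization it
has one over the algebraic closure of $F$, which gives (3). Proposition
\ref{charzero} shows that (3) implies (4). Proposition \ref{converse},
applied to a ring of $S$-integers of $F$, shows that (4) implies (2).
Finally, (2) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{oneprime}]
Suppose the ``only if'' part fails for every choice of $C$ and $p_0$. Then
for each $i$ there is a correspondence of complexity at most $\kappa$, in
characteristic $p_i>i$, that has an invariant form but no invariant
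projective connection with polar divisor of degree at most $i$. This
contradicts Proposition \ref{key}. Fix $C$ accordingly.

Now take any sequence $\sigma^{(i)}$ of complexity at most $\kappa$, with
$p_i \ra \infty$, having invariant projective connections with polar
divisors of degree at most $C$. Then $\sigma^{\infty}$ has an invariant
projective connection. The correspondence and the connection are defined
over a finitely generated ring $\cR \subset k^{\infty}$, which we embed in
$\bC$. The resulting complex correspondence is uniformizable by
Proposition \ref{charzero}. Localize $\cR$ as in Proposition
\ref{converse}. For a set of $i$ in the ultrafilter, the inclusion
$\cR \subset k^{\infty}$ comes from homomorphisms $\cR \ra \bF_{p_i}^a$,
along which $\sigma^{\infty}$ reduces to $\sigma^{(i)}$. These
$\sigma^{(i)}$ are reductions of a uniformizable correspondence, and they
have invariant forms. So there is no sequence of counterexamples to the
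remaining assertions with $p_i \ra \infty$, and it suffices to increase
$p_0$.
\end{proof}

\end{document}
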